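\documentclass[a4paper,12pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{remark}[lemma]{Remark}
\def\R{\mathbb R}
\def\e{\epsilon}
\def\p{\partial}
\def\n#1{\Vert#1\Vert}
\def\jb#1{\langle#1\rangle}
\def\Im{\operatorname{Im}}
\def\Re{\operatorname{Re}}
\def\sS{\mathsf S}

\begin{document}
\title{{\bf Counter-propagating water waves beyond the KdV time scale}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider gravity water waves of amplitude $\mu^2$ and wave length $\mu^{-1}$. Their normal form at order $\mu^5$ consists of two decoupled equations of the KdV hierarchy, and was known to be accurate for times of order $\mu^{-3}$. We prove that, for every $T$ and all small $\mu$, solutions with smooth Sobolev data exist and stay in the KdV regime up to time $T\mu^{-5}$. For localized data, the normal form gives the surface on this whole interval with a relative error which tends to zero uniformly. This is the time scale on which the fifth order terms have an effect of order one.
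\end{abstract}

\section{Introduction}

This paper concerns the length of time for which integrable equations describe long water waves of small amplitude. Let $\mu^{-1}$ be the wave length and $\mu^2$ the amplitude. For times of order $\mu^{-3}$ the surface is close to the sum of two counter-propagating solutions of KdV \cite{Cra,SW,BCL,Lan}, and the first correction was justified in \cite{Wri}. Bambusi \cite{Bam} combined Birkhoff normal form with Kodama's transformation \cite{Kod,HK}. He conjugated the system, up to order $\mu^7$, to two decoupled combinations of the first three flows of the KdV hierarchy. His comparison with true solutions also stops at times $\mu^{-3}$, and he asked whether one can reach $\mu^{-5}$, where the new terms become visible.

We show that one can reach $T\mu^{-5}$ with $T$ arbitrary. No smallness is assumed in the scaled variables, and the data may generate any number of solitons, together with radiation.

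\vskip10pt
We recall what is known on longer times. The recent survey \cite{BCM} still lists the restriction to $\mu^{-3}$ as a limitation of the theory. Hong and Jang \cite{HJ} gain a factor $|\log\mu|$ for the Boussinesq equation and the FPU chain. For water waves even existence is an issue. The lifespan of \cite{AL} is $\mu^{-3}$ in this regime. The cubic lifespan of \cite{HIT} is no longer, because the data have $L^2$ norm of order $\mu^{3/2}$.

\vskip10pt
The proof has three main ingredients. The first is a high frequency estimate which compensates the loss of derivatives in the normal form. It uses the good unknown \cite{Lan,AM}, conformal coordinates and a modified energy, as in \cite{HIT}; here the energy is built on the Hessians of the KdV integrals.

The second is that the linearized KdV flow grows at most linearly in time, with a constant which depends only on uniform bounds for the solution. We start from the classical use of squared eigenfunctions \cite{GGKM,Sac}, but use no scattering theory. Linear growth turns a residual of order $\mu^7$ into an error of order $T^2$, which is just not enough.

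The third ingredient closes this gap. As found in \cite{HK} (see also \cite{GPR}), the obstacle to integrability at order $\mu^7$ vanishes on solitons. We prove that it tends to zero in time average along every smooth solution of KdV. This is a weak form of soliton resolution, with no decay assumption (compare \cite{ES}). The argument is inspired by the sum rules of \cite{DK} and by Remling's theorem on reflectionless limit points \cite{Rem}.

The results are stated in Sect.~\ref{s2}, and Sect.~\ref{s3} contains the normal form. In Sect.~\ref{s4} we estimate the high frequencies, and in Sect.~\ref{s5} we prove existence. Sect.~\ref{s6} deals with KdV alone. The approximation theorem is proved in Sect.~\ref{s7}.

\section{Main result}\label{s2}

Take depth and gravity equal to one and put $\e=\mu^2$. We write the elevation as $\e\eta$ and the trace of the potential as $\mu\psi$, and we multiply the horizontal variable and the time by $\mu$. The equations are
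\begin{equation}\label{WW}
\eta_t=\mathcal G\psi,\qquad
\psi_t=-\eta-\frac\e2\psi_y^2+\frac{\e^2}2\,\frac{(\mathcal G\psi+\e\eta_y\psi_y)^2}{1+\e^3\eta_y^2},\qquad y\in\R .
\end{equation}
Here $\mathcal G\psi=\e^{-1}\phi_Y-\e\eta_y\phi_y$ at $Y=\e\eta$, where $\e\phi_{yy}+\phi_{YY}=0$ for $-1<Y<\e\eta$, with $\phi=\psi$ on the surface and $\phi_Y=0$ on the bottom. The physical time $T\mu^{-5}$ corresponds to $t=T\e^{-2}$. We use the characteristic variables
$$z=(r,s),\qquad r=\tfrac12(\eta+v),\qquad s=\tfrac12(\eta-v),\qquad v=\psi_y .$$
The system has the \emph{mirror symmetry} $(r,s)(y)\mapsto(s,r)(-y)$. We denote by $\n\cdot_n$ the norm of $H^n(\R)$, by $u_j$ the $j$-th space derivative of $u$, and by $K_n(u)=\int\frac12u_n^2+\dots$ the integrals of $u_t=-u_3+6uu_1$. Initial data are written $z^0=(r^0,s^0)$, and $\jb t=(1+t^2)^{1/2}$.

\begin{theorem}\label{exist}
There is an integer $N$ with the following property. For all $R,T>0$ there are $\e_*,C>0$, and $B$ depending only on $R$, such that, if $\e<\e_*$ and $\n{z^0}_{2N}\le R$, then the solution of \eqref{WW} exists for $|t|\le T\e^{-2}$ and fulfills $\n{z(t)}_N\le B$. Moreover each of $K_n(-\frac32r)$, $K_n(-\frac32s)$, $n\le N$, varies by at most $C\e^{1/4}$.
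\end{theorem}

To define the approximation, put $x^0(y)=y+\frac\e4\int_0^y(3r^0+s^0)$. Let $\varrho$ solve the integrable equation
\begin{equation}\label{NF}
\varrho_t=-\e\big(\tfrac16\varrho_3+\tfrac32\varrho\varrho_1\big)
-\tfrac{19}{360}\e^2\big(\varrho_5+15\varrho\varrho_3+30\varrho_1\varrho_2+\tfrac{135}2\varrho^2\varrho_1\big)
\end{equation}
with the initial datum given by
\begin{equation}\label{data}
\varrho(x^0(y),0)=\Big[r-\e\big(\tfrac{17}8r^2+\tfrac7{12}r_{yy}+\tfrac14rs+\tfrac18s^2+\tfrac1{12}s_{yy}\big)\Big](y,0).
\end{equation}
Set $r_a(y,t)=\varrho(x^0(y-t),t)$, define $s_a$ by mirror symmetry, and put
$$\mathcal E(t)=\n{r(t)-r_a(t)}_{L^\infty}+\n{s(t)-s_a(t)}_{L^\infty}.$$

\begin{theorem}\label{main}
In the setting of Theorem \ref{exist}, the following holds for $|t|\le T\e^{-2}$.
\begin{itemize}
\item[(i)] $\mathcal E(t)\le C(\e\jb t^{1/2}+\e^3t^2)$.
\item[(ii)] If also $\n{\jb yz^0}_{2N}\le R$, then $\mathcal E(t)\le C\e^{1/8}+\delta(\e)\,\e^4t^2$, where $\delta$ depends only on $R,T$, and $\delta(\e)\to0$ as $\e\to0$. In particular
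$$\lim_{\e\to0}\ \sup_{|t|\le T\e^{-2}}\mathcal E(t)=0 .$$
\end{itemize}
\end{theorem}

\begin{remark}
The soliton $\frac43\kappa^2\operatorname{sech}^2\kappa x$ of \eqref{NF} has speed $\frac\e6(2\kappa)^2+\frac{19}{360}\e^2(2\kappa)^4$. Thus the fifth order terms move it by a distance of order $T$. The coefficient $19/360$ is forced by the linear dispersion relation. It replaces the value $c_2=299/389$ printed in the arXiv version of \cite{Bam}.
\end{remark}

\begin{remark}
Theorem \ref{exist} and part (i) need no decay, and (i) is effective for physical times $o(\mu^{-4})$. Part (ii) needs a weight, which is stronger than the integrability assumed in \cite{Bam}. We obtain no rate for $\delta$, and we do not prove convergence in $L^2$.
\end{remark}

By the symmetry $(y,t)\mapsto(-y,-t)$ it suffices to treat $t\ge0$. We write $\tau=\e t$. The letter $d$ denotes an absolute constant, independent of $N$, which may increase from line to line.

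\section{Preliminaries: expansions and normal form}\label{s3}

\subsection{The vector field}

We give weight $2$ to $r,s,u$ and weight $1$ to $\p$. Write \eqref{WW} as $z_t=\mathcal X(z)$. We use two standard facts, valid for $\n z_d\le B$ and $\e$ small.

(W1) For $n$ large, a datum in $H^{n+2}$ gives a unique local solution in $C_tH^n$ \cite[Theorem 4.16]{Lan}. The depth and the Rayleigh--Taylor coefficient are $1+O(\e)$ here.

(W2) The map $\mathcal X:H^{n+d}\to H^n$ is $C^2$, uniformly in $\e$, and $\n{\mathcal X(z)}_n\le C_n\n z_{n+d}$. One has $r_t=-\p J^r$ and $s_t=-\p J^s$, with $J^s(r,s)=-J^r(s,r)$ and
\begin{equation}\label{flux}
\begin{split}
J^r={}&r+\e\big(\tfrac34r^2-\tfrac12rs-\tfrac14s^2+\tfrac16r_2-\tfrac16s_2\big)\\
&+\e^2\big(\tfrac1{15}v_4+\tfrac12(\eta v_1)_1-\tfrac14v_1^2\big)+\e^3J_3+\e^4\tilde J .
\end{split}
\end{equation}
Here $J_3$ is a differential polynomial of weight $8$, and $\n{\tilde J}_n\le C_n\n z_{n+d}$.

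The estimates (W2) are those of \cite[Chapter 3]{Lan} in tame form. We recall how they are obtained. The substitution $Y=\e\eta+(1+\e\eta)Y'$ gives $\nabla^\mu\cdot(I+\e P)\nabla^\mu\phi=0$ on a flat strip, where $\nabla^\mu=(\mu\p_y,\p_{Y'})$ and $P$ is a smooth function of $Y',\eta,\mu\eta_y$. Energy estimates for $\p_y^n\phi$ and Moser's inequalities give uniform bounds, linear in the highest norm. One applies them to $\phi$, to its differentials, and to the remainder of its formal series.

\subsection{The KdV hierarchy}

Let $L=-\p^2+u$ and $\mathcal D_\zeta=-\p^3+4(u-\zeta)\p+2u_1$. The hierarchy is defined by $p_{-1}=\frac12$ and $X_j=\p p_j=\mathcal D_0p_{j-1}$, where $p_j$ has weight $2j+2$. Thus
$$X_1=-u_3+6uu_1,\qquad X_2=u_5-10uu_3-20u_1u_2+30u^2u_1 .$$
The fields $X_j$ commute and preserve all the $K_n$, and $K_0,\dots,K_n$ control $\n u_n$. The flows of $X_1$ and $X_2$ are global in $H^n$ for large $n$ \cite{BS,KP}, and are smooth on the Schwartz space.

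The polynomial $\mathcal P_j=2\sum_{i=0}^j(4\zeta)^{j-i}p_{i-1}$ fulfills $\mathcal D_\zeta\mathcal P_j=2X_j$. The equation $u_t=X_j$ is the compatibility condition of
\begin{equation}\label{Lax}
L\varphi=\zeta\varphi,\qquad\varphi_t=\mathcal P_j\varphi_x-\tfrac12(\p_x\mathcal P_j)\varphi .
\end{equation}
The second equation can also be written $\varphi_t=\mathcal B_j\varphi$, with $\mathcal B_j$ a skew-symmetric differential operator. A product of two solutions of \eqref{Lax} is annihilated by $\mathcal D_\zeta$, and solves the adjoint of the linearization of $u_t=X_j$ (see \cite{GGKM}; for $j=1,2$ this is checked by substitution). Finally,
$$\Delta(u):=uu_2-u_1^2-u^3$$
vanishes on the solitons, for which $u_2=cu+3u^2$ and $u_1^2=cu^2+2u^3$.

\subsection{The normal form}

We realize the nonlocal part of the transformations of \cite{Bam,Kod} as a change of the space variable. Define $\mathsf r$ by $\mathsf r_y=r$, $\mathsf r_t=-J^r$, $\mathsf r(0,0)=0$, and $\mathsf s$ in the same way. Put
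$$x=y-t+\tfrac\e4(3\mathsf r+\mathsf s).$$
Then $x_y$ and $x_t$ are given by $z$ and the fluxes, with no primitives.

\begin{proposition}\label{pnf}
There are differential polynomials $\Sigma_k$ of weight $2k+2$, with $\Sigma_1(s)=\frac18s^2+\frac1{12}s_2$, such that
\begin{gather*}
\tilde r=r-\sum_{k=1}^3\e^k\Sigma_k(s),\qquad\tilde s=s-\sum_{k=1}^3\e^k\Sigma_k(r),\\
u=-\tfrac32\big[\tilde r-\e\big(\tfrac{17}8\tilde r^2+\tfrac7{12}\tilde r_{yy}+\tfrac14\tilde r\tilde s\big)\big]
\end{gather*}
fulfill, in the coordinates $(x,t)$, the equations $\tilde s_t=2\tilde s_x+\e h'$ and
\begin{equation}\label{ueq}
u_t=\tfrac\e6X_1(u)-\tfrac{19}{360}\e^2X_2(u)+\e^2\mathcal C+\e^3F(u)+\e^3\gamma_0\,\tilde s_x\Delta(-\tfrac32\tilde s)+\e^4h .
\end{equation}
Here $\gamma_0$ is a constant, $F$ is a differential polynomial of weight $9$, and $\n h_n+\n{h'}_n\le C_n\n z_{n+d}$. The polynomial $\mathcal C$ has bounded coefficients and is \emph{mixed}: each monomial contains a factor $\p^iu$ and a factor $\p^j\tilde s$.
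\end{proposition}

\proof At order $\e^k$, the term $\Sigma_k$ adds $-2\p\Sigma_k(\tilde s)$ to $(\p_t+\p_y)\tilde r$. The polynomials in $\tilde s$ of weight $5$ or $7$ are total derivatives. In weight $9$ the total derivatives have codimension one, and $\tilde s_1\Delta(-\frac32\tilde s)$ is not one of them, since its integral is a nonzero multiple of $\int\tilde s_1^3$. We can therefore remove all the terms in $\tilde s$ alone up to order $\e^3$, except for the one displayed in \eqref{ueq}.

The mixed term of order $\e$ is $\frac\e2(\tilde r\tilde s)_y$. Since $x_t+x_y=\frac\e2s+O(\e^2)$, the change of variable cancels $\frac\e2\tilde r_y\tilde s$. The term $\frac14\tilde r\tilde s$ in $u$ cancels $\frac\e2\tilde r\tilde s_y$.

To find the terms in $\tilde r$ alone we set $\tilde s=0$ and omit the tildes. By \eqref{flux},
$$r_t+r_y=-\e\p\big(\tfrac34r^2+\tfrac16r_2\big)-\e^2\p\big(\tfrac{19}{360}r_4+\tfrac5{12}rr_2+\tfrac5{24}r_1^2-\tfrac1{16}r^3\big)+O(\e^3),$$
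as in \cite{Bam}. Moreover $x_y=1+\frac34\e r+O(\e^2)$ and $x_t+x_y=-\frac34\e^2(\frac34r^2+\frac16r_2)+O(\e^3)$. At order $\e^2$, the change of variable adds $-\frac34(\frac12rr_3+\frac12r_1r_2+\frac34r^2r_1)$ to the right hand side. The corrections $-\frac{17}8r^2$ and $-\frac7{12}r_2$ add $-\frac{17}8(r_1r_2+\frac32r^2r_1)$ and $\frac74r_1r_2$ respectively. The total is
$$-\tfrac{19}{360}r_5-\tfrac{19}{24}rr_3-\tfrac{19}{12}r_1r_2-\tfrac{57}{16}r^2r_1 ,$$
which is the second term of \eqref{NF}. The substitution $u=-\frac32\varrho$ turns \eqref{NF} into the first two terms of \eqref{ueq}.

We inverted the transformations only modulo $\e^4$. All remainders are thus estimated by (W2) and Moser's inequalities.\qed

\begin{lemma}\label{shift}
If $\n z_N\le B$ on $[0,t]$ and $t\le T\e^{-2}$, then
$$|\mathsf r(y,t)-\mathsf r(y-t,0)|+|\mathsf s(y,t)-\mathsf s(y+t,0)|\le C\jb\tau^{1/3}.$$
Hence $|x(y,t)-x^0(y-t)|\le C\e\jb t^{1/2}$. For data as in Theorem \ref{main}(ii) one has $|\mathsf r|+|\mathsf s|\le C\e^{-1/3}$.
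\end{lemma}

\proof Convolution with a bump of mass one and width $\ell\ge1$ changes $\mathsf r$ by $O(\ell^{1/2})$. By \eqref{flux}, the convolution of $(\p_t+\p_y)\mathsf r=r-J^r$ is $O(\e/\ell+\e^2)$. Take $\ell=\jb\tau^{2/3}$, and argue in the same way for $\mathsf s$. Finally $|\int_{y-t}^{y+t}s^0|\le Ct^{1/2}$, and weighted data are integrable.\qed

\section{The high frequencies}\label{s4}

\begin{proposition}\label{smooth}
Given $M$, let $N$ be large enough. If $\n{z^0}_{2N}\le R$ and $\n z_N\le B$ on $[0,t_*]$, with $t_*\le T\e^{-2}$ and $\e$ small, then $\n z_{N+M}\le C\e^{-2}$ on $[0,t_*]$.
\end{proposition}

Throughout this section we make the assumptions of the proposition. For coefficients, $O(\e^k)$ refers to the norm of $W^{N-d,\infty}$.

\subsection{The linearized equation in conformal coordinates}

Let $V=\phi_y$ and $W=\e^{-1}\phi_Y$ at the surface, and let $(\dot\eta,\dot\psi)$ be a variation. By the formula for the shape derivative of $\mathcal G$ \cite[Theorem 3.21]{Lan}, the linearized equations for $\dot\eta$ and $q=\dot\psi-\e^2W\dot\eta$ are
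$$\dot\eta_t+\e(V\dot\eta)_y=\mathcal Gq,\qquad q_t+\e Vq_y+\mathfrak a\dot\eta=0,\qquad\mathfrak a=1+\e^2(W_t+\e VW_y).$$

Let $\beta$ solve $\e\beta_{yy}+\beta_{YY}=0$, with $\beta=0$ on the surface and $\beta=-1$ on the bottom. Let $\alpha$ be its conjugate: $\alpha_y=\beta_Y$, $\alpha_Y=-\e\beta_y$. The elliptic estimates recalled above give $\beta=(Y-\e\eta)/(1+\e\eta)+O(\e^2)$. They also bound $\mathcal I=\e^{-1}\int(1+Y)\beta_y\,dY$ and its first two time derivatives in $H^{N-d}$.

We restrict $\alpha$ to the surface and put $m=d\alpha/dy$. Integrating the equation for $\beta$ against $1+Y$ gives $(1+\e\eta)m=1-\e^2\mathcal I_y$, that is
$$m=1-\e\eta-\e^2\mathcal I_y+\e^2\,\frac{\eta(\eta+\e\mathcal I_y)}{1+\e\eta}.$$
The time derivative of the last fraction is bounded in $L^1$. Hence we can normalize $\alpha$ so that $\alpha_t=\e v+O(\e^2)$.

In the variable $\alpha$ one has $\mathcal G=-m\Gamma^2$, where
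$$\Gamma=i\omega(D),\qquad\omega(\xi)=\xi c(\xi),\qquad c(\xi)=\sqrt{\tanh(\mu\xi)/(\mu\xi)} .$$
Put $a=\sqrt{\mathfrak am}=1-\frac\e2\eta+O(\e^2)$ and $b=\alpha_t+\e Vm=2\e v+O(\e^2)$. In the coordinates $(\alpha,t)$, the functions $P=a\dot\eta/m$ and $Q=c(D)q_\alpha$ solve
\begin{equation}\label{PQ}
P_t+(bP)_\alpha-\frac{a_t+ba_\alpha}aP+a\Gamma Q=0,\qquad Q_t+\Gamma\big(b\,c(D)^{-1}Q+aP\big)=0 .
\end{equation}
We denote by $\mathcal T(t)$ the invertible linear map $\dot z\mapsto w=(w_+,w_-)=(P+Q,P-Q)$, and write \eqref{PQ} as $w_t+\mathcal Aw=0$. Let $\mathcal A^\flat$ be obtained from $\mathcal A$ by replacing each multiplication by a paraproduct.

\subsection{A modified energy}

\begin{lemma}\label{energy}
Given $M'$, let $N$ be large enough, and let $n\ge M'$ be an integer. If $w_t+\mathcal A^\flat w=G$ on $[0,t_*]$, then
$$\n{w(t)}_n\le C\n{w(0)}_n+C\e^{-2}\sup\big(\n G_n+\n w_{n-M'}\big).$$
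\end{lemma}

\proof All products of $w$ with coefficients are paraproducts. We use their symbolic calculus \cite{Met} up to a finite order which depends only on $M'$; this fixes the regularity $N$. Call a term \emph{negligible} if it is bounded by
$$C\big(\e^2\n w_n^2+\n w_{n-M'}^2+\n w_n\n G_n\big).$$
In particular we may restrict all symbols to $|\xi|\ge1$.

Let $\sS^k$ be the symbols $\sigma(\xi)$ of order $k$, uniformly in $\e$. Put $\nu=1-\omega'$. This is an even symbol of order zero in $\mu\xi$. It is positive and at most $1$ for $\xi\ne0$, it has a double zero at the origin, and it tends to $1$ at infinity. Thus $\nu\in\sS^0\cap\e\sS^2$, and every even symbol of order zero in $\mu\xi$ which vanishes at the origin belongs to $\nu\sS^0$. This applies to $c-1$, to $\xi^kc^{(k)}/c$ for $k\ge1$, and to $\xi^{k-1}\omega^{(k)}$ for $k\ge2$. Also $1/\omega\in\sS^{-1/2}$.

By \eqref{PQ}, $\p_tw_\pm+b\p w_\pm\pm a\Gamma w_\pm-G_\pm$ is an operator of order zero and size $\e$ applied to $w$. Expanding the commutators $[\Gamma,a]$ and $[c(D),b]$, we find more precisely
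\begin{equation}\label{w+}
\begin{split}
\p_tw_+={}&-\Gamma w_+-\tfrac32\e\,\p(rw_+)+\e\big(\tfrac52s\p+2s_\alpha\big)w_++\tfrac\e2\eta\,\p(c-1)w_+\\
&+\e\sum_{k\ge1}l_k\sigma_k(D)w_++\e\sum_{k\ge1}l'_k\sigma'_k(D)w_-+\dots
\end{split}
\end{equation}
Here $\sigma_k\in\nu\sS^{1-k}$ and $\sigma_k'\in\sS^{1-k}$, while $l_k,l_k'$ stand for linear combinations of $r_k$ and $s_k$. The dots contain $G_+$, terms of very negative order, and terms of size $\e^2$ and order at most one whose principal part is skew-symmetric. They give negligible contributions below. In the same coordinates
\begin{equation}\label{ral}
r_t=-r_\alpha-\e\big(\tfrac16r_3+\tfrac32rr_1\big)+\tfrac52\e sr_\alpha+\e\big(\tfrac12rs_\alpha+\tfrac14\p(s^2)+\tfrac16s_3\big)+O(\e^2).
\end{equation}

\emph{Removable forms.} For a differential polynomial $f$ in $r,s$ write $[f,\sigma]_\pm=\Re\langle f\sigma(D)w_+,w_\pm\rangle$. Call a form \emph{removable} if, up to negligible terms, it is the time derivative of a quadratic form bounded by $C\e\n w_n^2$. The following forms are removable:
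\begin{itemize}
\item[(a)] $\e[f,\sigma]_-$, for $\sigma\in\sS^{2n}$;
\item[(b)] $\e[r_k,\nu\sigma]_+$ and $\e[s_k,\sigma]_+$, for $k\ge1$ and $\sigma\in\sS^{2n}$;
\item[(c)] $\e[f(r)\,\p g(s),\sigma]_+$, for $\sigma\in\sS^{2n-2}$.
\end{itemize}
For (a), differentiate $\e[f,\sigma/(i\omega)]_-$. The transport $b\p$ enters only through a commutator, and $(a-1)\Gamma$ gives a negligible term. One obtains $-2\e[f,\sigma]_-$, plus forms of type (a) whose order is lower by $1/2$. Then iterate. For (b) and (c) use the identity, valid up to negligible terms,
$$\frac d{dt}\e[f,\sigma]_+=\e[f_t+f_\alpha,\sigma]_+-\e[f_\alpha,\nu\sigma]_++\e\sum_{k\ge2}[\p^kf,\nu\sS^{1-k}\sigma]_+ .$$
For $f=r_{k-1}$ the leading term is $-\e[r_k,\nu\sigma]_+$. For $f=s_{k-1}$ it is $\e[s_k,(2-\nu)\sigma]_+$, and $2-\nu\ge1$. Iteration on the order gives (b). For the product $f(r)g(s)$ the leading term is $2\e[f\p g,\sigma]_+$, and the others are negligible because $\e\nu\sS^{2n-2}\subset\e^2\sS^{2n}$. This gives (c).

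\emph{The energy.} The Hessian of $K_n$ at $-\frac32r$ is $\n{\p^nw}_0^2+\sum_{j\ge1}\int f_j(r)(\p^{n-j}w)^2$, where $f_j$ has weight $2j$. In particular $f_1$ is a multiple of $r$. Define
$$E_+=\n{\p^nw_+}_0^2+\sum_{j=1}^{M'}\langle f_j(r)\p^{n-j}w_+,\p^{n-j}w_+\rangle .$$
Write $\Gamma=\p+\frac\e6\p^3+i\omega_2(D)$, so that $\omega_2'\in\e\nu\sS^2$. We list the contributions of \eqref{w+} and \eqref{ral} to $dE_+/dt$.

1. The terms $-\p-\frac\e6\p^3-\frac32\e\p r$ in \eqref{w+}, and the first two terms of \eqref{ral}, are the linearized KdV equation and KdV. Differentiating $dK_n\,X_1=0$ twice shows that along them the derivative of the full Hessian is a form of order zero. The part omitted from $E_+$ has a derivative of order at most $2(n-M')$. So this contribution is negligible.

2. The operator $\omega_2(D)$ enters through its commutator with $f_j$. This is of type (b) for $j=1$, and negligible for $j\ge2$.

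3. The transport $\frac52\e s\p$ acts on both $w_+$ and $r$. Since $E_+$ is translation invariant, after integration by parts each resulting term contains a derivative of $s$. These terms are of type (b) or (c). So are those coming from $2\e s_\alpha w_+$ and from the last bracket in \eqref{ral}.

4. The terms of \eqref{w+} containing $c-1$ or $\sigma_k$ carry a factor $\nu$, and their first order part is skew-symmetric. They give forms of type (b) on $\n{\p^nw_+}_0^2$, and negligible forms on the rest of $E_+$.

5. The terms containing $w_-$ are of type (a).

We treat $w_-$ by mirror symmetry. We obtain a form $E=E_++E_-+O(\e\n w_n^2)$ whose derivative is negligible. By interpolation $\frac12\n w_n^2-C\n w_{n-M'}^2\le E\le C\n w_n^2$, and Gronwall's lemma concludes. The a priori regularity of $w$ follows from existence and uniqueness for this linear system, whose principal part is skew-symmetric.\qed

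\subsection{Proof of Proposition \ref{smooth}}

Let $\Pi_\lambda$ be the dyadic Littlewood--Paley projectors, and let $\tilde\Pi_\lambda$ denote enlarged ones. Put $\Lambda=\lambda^{3/4}$, so that $\Lambda^{-2N}=\lambda^{-3N/2}$. First,
\begin{equation}\label{loc}
\n{\Pi_\lambda\mathcal T^{\pm1}f}_0\le C\lambda^d\big(\n{\tilde\Pi_\lambda f}_0+\Lambda^{-N}\n f_d\big).
\end{equation}
Indeed, mollify the coefficients and the change of variable in $\mathcal T^{\pm1}$ at frequency $\Lambda$. This changes the operator by $O(\Lambda^{d-N})$ from $H^d$ to $L^2$. By nonstationary phase, the mollified operator maps the frequencies not comparable to $\lambda$ into frequency $\lambda$ with norm $O(\lambda^{-\infty})$.

Call a family $f^\lambda$ a \emph{remainder} if $\n{f^\lambda}_d\le C\lambda^d\Lambda^{-N}$ and $\n{\tilde\Pi_\lambda f^\lambda}_0\le C\lambda^d\Lambda^{-2N}$. By \eqref{loc}, $\mathcal T$ preserves remainders.

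Let $z^\lambda=z-\Pi_{\le\Lambda}z$ and $w^\lambda=\mathcal Tz^\lambda$. Both are $O(\Lambda^{d-N})$ in $H^d$, and
$$\p_tz^\lambda-d\mathcal X(z)z^\lambda=\big[\mathcal X(\Pi_{\le\Lambda}z)-\Pi_{\le\Lambda}\mathcal X(z)\big]+\big[\mathcal X(z)-\mathcal X(z-z^\lambda)-d\mathcal X(z)z^\lambda\big].$$
The first bracket is $O(\Lambda^{d-N})$ in $H^d$, and its part at frequency $\lambda$ is $O(\lambda^{-\infty})$ by the tame estimate in (W2). The second bracket is quadratic in $z^\lambda$. So $\p_tw^\lambda+\mathcal Aw^\lambda$ is a remainder.

Next, $\n{\Pi_\lambda(\mathcal A-\mathcal A^\flat)w^\lambda}_0\le C\lambda^{d-N}\n{w^\lambda}_d$, because only frequencies $\gtrsim\lambda$ of the coefficients contribute. Also $w^{\lambda'}-w^\lambda$ is a remainder when $\lambda'\sim\lambda$. Therefore $w=\sum_\lambda\Pi_\lambda w^\lambda$ fulfills
\begin{equation}\label{ww}
\n{\tilde\Pi_\lambda(w-w^\lambda)}_0+\n{\Pi_\lambda(w_t+\mathcal A^\flat w)}_0\le C\lambda^{d-3N/2}.
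\end{equation}
Moreover $\n w_{N-d}\le C$, and $\n{w(0)}_{3N/2-d}\le C$ because $z^0\in H^{2N}$.

For $N$ large, Lemma \ref{energy} with $n=N+M+d$ and $M'=M+2d$ gives $\n w_n\le C\e^{-2}$. For large $\lambda$ one has $\Pi_\lambda z=\Pi_\lambda\mathcal T^{-1}w^\lambda$. Then \eqref{loc} and \eqref{ww} give the result.\qed

\section{Long time existence}\label{s5}

The two waves are transversal. Let $I$ be a time interval of length at most $1/\e$, and let $\Omega$ be $\R$ or a half line. Then
\begin{equation}\label{bil}
\n{\p^iu\,\p^j\tilde s}_{L^2(I\times\Omega)}\le CB_1^d\sup_I\big(\n u_{H^{i+d}(\Omega)}+\e^2\big),
\end{equation}
where $B_1=1+\sup_I\n z_{\max(i,j)+d}$. Indeed, \eqref{ueq} bounds $\n{\sup_I|\p^iu|}_{L^2(\Omega)}$ by the right hand side. For $f=\p^j\tilde s$ one has $\frac d{dt}\int_{-\infty}^xf^2=2f(x)^2+O(\e B_1^2)$, which bounds $\sup_x\n{f(x,\cdot)}_{L^2(I)}$.

\medskip\noindent{\it Proof of Theorem \ref{exist}.}
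Assume $\n z_N\le B$ on $[0,t_*]$, with $t_*\le T\e^{-2}$. By Proposition \ref{smooth} and interpolation, $B_1=1+\sup\n z_{N+d}\le C\e^{-2d/M}$. We fix $M$, and then $N$, so that all the powers $B_1^d$ below are at most $C\e^{-1/4}$.

Let $n\le N$. The first two terms of \eqref{ueq} preserve $K_n(u)$, and $|dK_n(u)f|\le C\n f_N$. By \eqref{bil} and Cauchy--Schwarz, $\mathcal C$ changes $K_n(u)$ by at most $C\e^2\e^{-1/2}B_1^d$ on each interval of length $1/\e$. There are $O(1/\e)$ such intervals. The remaining terms contribute $C\e^3t_*B_1^d$. Thus $K_n(u)$ varies by at most $C\e^{1/4}$.

It differs from $K_n(-\frac32r)$ by $O(\e B_1^d)$, and the mirror argument applies to $s$. For $\e$ small it follows that $\n z_N\le B_0(R)$, independently of $B$ and $T$. Take $B=2B_0(R)$. Since $z(t_*)\in H^{N+2}$, (W1) continues the solution past $t_*$, and a continuity argument ends the proof.\qed

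\medskip
From now on $k$ is a fixed integer, chosen in Sect.~\ref{s6}, and $N$ is much larger than $k$.

\begin{lemma}\label{sep}
For data as in Theorem \ref{main}(ii), every mixed polynomial $\mathcal C$ of order at most $d$ with bounded coefficients fulfills
$$\int_0^{T\e^{-2}}\n{\mathcal C}_{W^{k,1}}\,dt\le C\e^{-7/8}.$$
\end{lemma}

\proof Fix $t_1\in[1,T\e^{-2}]$. For $\ell\sim t_1$ put
$$\mathcal M(\ell)=\sup_{t\le t_1}\n u^2_{L^2(x<-\ell)},\qquad U=\sup_{t\le t_1}\n u_{H^{k+d}(x<-\ell)} .$$
By interpolation $U\le C\mathcal M(\ell)^{9/20}$. Multiply \eqref{ueq} by $u$ and by a smooth cutoff equal to $1$ for $x<-2\ell$ and to $0$ for $x>-\ell$.

Since $uX_1$ and $uX_2$ are total derivatives, they contribute $C\e t_1\ell^{-1}U^2$. The terms $F$ and $h$ contribute $C\e U^2+C\e^2U$. By \eqref{bil}, the term $\mathcal C$ contributes $C\e^{1/2}U(U+\e^2)$, and the term in $\tilde s$ alone contributes $C\e^{3/2}(U+\e^2)$. With $A=t_1^{-2}+\e^{5/2}$ we get
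$$\mathcal M(2\ell)\le C\big(A+\e^{1/2}\mathcal M(\ell)^{9/10}\big)\le C\big(A+\e^{1/4}\mathcal M(\ell)\big).$$
Ten iterations give $\mathcal M(t_1/2)\le CA$.

By Lemma \ref{shift}, $x=y-t+O(\e^{2/3})$. Hence the $H^{k+d}$ norm of $u(t)$ on $y<0$ is at most $C(\jb t^{-9/10}+\e^{9/8})$. The same holds for $\tilde r$, and by mirror symmetry for $\tilde s$ on $y>0$. This bounds $\n{\mathcal C}_{W^{k,1}}$, and we integrate in time.\qed

\section{The KdV flow over long times}\label{s6}

\subsection{Linear growth of the linearized flow}

Let $S_t$ be the flow of $X=\beta_1X_1+\beta_2X_2$, where $|\beta_1|,|\beta_2|\le1$.

\begin{proposition}\label{lin}
There is $k$ with the following property. Let $u(t')=S_{t'}u(0)$ be a Schwartz solution with $\n{u(t')}_{C^k}\le B$ for $0\le t'\le t$. Let $w$ be a Schwartz solution of the linearized equation, with $w(0)$ supported in $[y_0-1,y_0+1]$. Then
$$|w(x,t)|\le C(B)\,\jb t\,\big(1+\jb t^{-3/2}|x-y_0|\big)^{-2}\,\n{w(0)}_{W^{k,1}} .$$
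\end{proposition}

\proof Rescaling the $\beta_i$ and reflecting, we may assume $t\ge1$ and $x\ge y_0-1$. We normalize $\n{w(0)}_{W^{k,1}}=1$.

\emph{Step 1: a representation formula.} For $\zeta=E+i\sigma\notin\R$, let $\varphi_\pm$ be solutions of the Lax system of $X$ which are square integrable at $\pm\infty$, with $\varphi_+\varphi_-'-\varphi_+'\varphi_-=1$. For $p=(x,t)$ and $q=(y,t')$ put
$$A_+=\varphi_+(p)\varphi_-(q),\qquad A_-=\varphi_-(p)\varphi_+(q).$$
At equal times, the Green function $G(x,y)$ of $L$ is $A_+$ for $y\le x$ and $A_-$ for $y\ge x$. The difference $A_+-A_-$ is entire in $\zeta$, since it solves the Lax system in $p$ with data $(0,-1)$ at $q$.

For $\chi\in C_c^\infty(\R)$ with almost analytic extension $\tilde\chi$, write $\jb{\chi,f}=\frac1\pi\int\bar\p\tilde\chi\,f\,dE\,d\sigma$. For $f$ holomorphic off $\R$, with polynomial growth in $1/\sigma$, this does not depend on the extension. It vanishes when $f$ is entire. Hence
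\begin{equation}\label{I}
I_\chi(p,q):=\jb{\chi,A_+^2}=\jb{\chi,2A_+A_--A_-^2}.
\end{equation}
As a function of $q$, this solves the adjoint linearized equation. It is bounded in $y$ together with its derivatives, by the first expression for $y\le x$ and by the second for $y\ge x$. Thus $\int I_\chi w(y,t')\,dy$ does not depend on $t'$.

Take $t'=t$ and $\chi=\chi_0(E/\lambda)$, with $\chi_0=1$ on $[-1,1]$ and supported in $[-2,2]$. By scaling, $\lambda^{1/2}G(x,y;\lambda\zeta)$ differs by $O(\lambda^{-1}\sigma^{-2})$ from the free Green function at the points $\lambda^{1/2}x$, $\lambda^{1/2}y$. As $\lambda\to\infty$, $I_\chi$ therefore converges boundedly to $0$ for $y<x$, and to $\jb{\chi_0,-1/(2\zeta)}=\frac12$ for $y>x$. Differentiating in $x$ we get
\begin{equation}\label{rep}
w(x,t)=-2\sum_\lambda\int\p_xI_{\chi_\lambda}(p,(y,0))\,w(y,0)\,dy ,
\end{equation}
where the locally uniform convergence is shown below. The sum is over dyadic $\lambda\ge\lambda_0$, with $\lambda_0=\lambda_0(B)$ large. The function $\chi_{\lambda_0}$ is supported in $[-2\lambda_0,2\lambda_0]$, and the other $\chi_\lambda$ in $[\lambda/2,2\lambda]$, because $L\ge-B$.

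We claim that, for every $M$ (with $k$ large accordingly), for $y\le x+2$, and for every $\chi$ with the support of $\chi_\lambda$ and bounded derivatives,
\begin{equation}\label{block}
|\p_xI_\chi(p,(y,0))|\le C\lambda^d(1+t\lambda^{-M})\Big(1+\frac{|x-y|}{\lambda^dt}\Big)^{-4},
\end{equation}
where $d$ does not depend on $M$. Write $f\preceq g$ for $f\le C\lambda^dg$. We work with $E$ within distance $1$ of the support of $\chi$, and with $0<\sigma\le1$; negative $\sigma$ follows by conjugation. There the transfer matrices over bounded distances, and their $\zeta$-derivatives, are $\preceq1$.

\emph{Step 2: the mass to the left of a point.} Fix a smooth $\theta$, equal to $1$ on $(-\infty,0]$ and to $0$ on $[1,\infty)$, with $\theta'<0$ in between. Put $\Psi_\pm=(\varphi_\pm,\varphi_\pm')$ and
$$\mathcal N_\zeta(x,t')=\int\theta(y-x)|\varphi_-(y,t')|^2dy,\qquad e_\zeta=\Psi_-/\sqrt{\mathcal N_\zeta}.$$
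Up to powers of $\lambda$, $\mathcal N$ is comparable to $\int_{-\infty}^x|\varphi_-|^2$, and $\p_x\mathcal N$ is comparable to $|\Psi_-|^2$. In particular $|e|\preceq1$. Since the $\mathcal B_j$ are skew-symmetric, $\p_{t'}\mathcal N$ involves only $\varphi_-$ on $[x,x+1]$. So $\p_{t'}\mathcal N$ and $\p_x\mathcal N$ are Hermitian forms in $\Psi_-(x,t')$, whose coefficients and their $\zeta$-derivatives are $\preceq1$.

Let $m_-=\varphi_-'/\varphi_-$. Then $-m_-$ is a Herglotz function and
\begin{equation}\label{weyl}
\frac{|\Psi_-|^2}{\int_{-\infty}^x|\varphi_-|^2}=\sigma\,\frac{1+|m_-|^2}{|\Im m_-|}\ge2\sigma .
\end{equation}
We also have
\begin{equation}\label{adia}
|e_\zeta|^2\preceq\sigma+\lambda^{-M}.
\end{equation}
This is trivial for $\lambda=\lambda_0$. For the other blocks, let $\mathcal P=\mathcal P_M(x,E)$ and consider
$$\mathcal J=\mathcal P|\varphi'|^2-\mathcal P'\Re(\bar\varphi\varphi')+\big(\tfrac12\mathcal P''+(E-u)\mathcal P\big)|\varphi|^2 .$$
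It is comparable to $E^M(|\varphi'|^2+E|\varphi|^2)$, and $\mathcal J'=-X_M(u)|\varphi|^2+O(\sigma\mathcal J)$. Thus $\mathcal J$ changes by a bounded factor over the distance $(\sigma+\lambda^{-M})^{-1}$, which gives \eqref{adia}.

\emph{Step 3: nearby energies travel together.} Let $\gamma\le1$, $\zeta_j=j\gamma+i\gamma$, and let $\mathcal Q_j$ be the box $|E-j\gamma|\le\gamma$, $0<\sigma\le\gamma$. Follow the level curve $x(t')$ of $\mathcal N_{\zeta_j}$ through $p$, down to a point $(y_j,0)$. Its speed is $\preceq1$, so $|x-y_j|\preceq t$. Along this curve
$$\frac d{dt'}\log\mathcal N_\zeta=\mathcal H_\zeta(e_\zeta),\qquad\mathcal H_{\zeta_j}(e_{\zeta_j})=0,$$
where the Hermitian form $\mathcal H_\zeta$ and its $\zeta$-derivative are $\preceq1$.

Let $\zeta\in\mathcal Q_j$. The Wronskian identity and Cauchy--Schwarz give $|\det(e_\zeta,e_{\zeta_j})|\le C\gamma$. So the component of $e_\zeta$ orthogonal to $e_{\zeta_j}$ has norm at most $C\gamma/|e_{\zeta_j}|$.

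The fraction on the right of \eqref{weyl} is twice the hyperbolic cosine of the hyperbolic distance between $-m_-$ and $i$. By the Schwarz--Pick lemma it changes by a factor at most $C\gamma/\sigma$ between $\zeta_j$ and $\zeta$. Hence $|e_\zeta|\preceq|e_{\zeta_j}|$, and therefore
$$|\mathcal H_\zeta(e_\zeta)|\preceq\gamma+\gamma|e_\zeta|/|e_{\zeta_j}|\preceq\gamma .$$
We choose $\gamma=\lambda^{-d}/t$ and conclude that
\begin{equation}\label{char}
C^{-1}\mathcal N_\zeta(p)\le\mathcal N_\zeta(y_j,0)\le C\mathcal N_\zeta(p)\qquad\text{for all }\zeta\in\mathcal Q_j .
\end{equation}

\emph{Step 4: proof of \eqref{block}.} Let
$$\mathcal Y_\zeta(p)=\n{G(x,\cdot)}_0^2+\n{\p_xG(x,\cdot)}_0^2=\int\frac{d\mu_p(E')}{|E'-\zeta|^2},$$
where $\mu_p$ is the trace of the matrix spectral measure at $p$. One has $\int d\mu_p/(1+E'^2)\le C$. Consequently
$$\mathcal N|\Psi_+|^2\preceq\mathcal Y,\qquad\mathcal Y_\zeta\le C(\gamma/\sigma)^2\mathcal Y_{\zeta_j}\ \text{ on }\mathcal Q_j,\qquad\sum_j\gamma^2\mathcal Y_{\zeta_j}\preceq1 .$$
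Split $\chi=\sum\chi_j$ at scale $\gamma$, with $\tilde\chi_j$ supported in $\mathcal Q_j$ and its conjugate, and $|\bar\p\tilde\chi_j|\le C\gamma^{-1}(\sigma/\gamma)^8$. Let $q=(y,0)$ and $\varpi=\gamma+\lambda^{-M}$.

If $y\le y_j$ we use the first expression in \eqref{I}. By \eqref{adia} and \eqref{char},
$$|\p_xA_+^2|\le2|\Psi_+(p)|^2|e(q)|^2\mathcal N(q)\preceq\varpi\,\mathcal Y(p)\,\frac{\mathcal N(q)}{\mathcal N(y_j,0)} .$$
By \eqref{weyl}, the last quotient is at most $\exp(-\sigma(y_j-y)/(C\lambda^d))$.

If $y\ge y_j$ we use the second expression. Now $\mathcal N(p)\le C\mathcal N(q)$, so
$$|\p_xA_-^2|\le2|e(p)|^2\mathcal N(p)|\Psi_+(q)|^2\preceq\varpi\,\mathcal Y(q),\qquad|\p_x(A_+A_-)|\preceq\varpi\big(\mathcal Y(p)+\mathcal Y(q)\big).$$
Integrating and summing over $j$ gives $|\p_xI_\chi|\preceq\varpi/\gamma\preceq1+t\lambda^{-M}$. When $x-y\ge C\lambda^dt$ only the first case occurs. The exponential, multiplied by $(\sigma/\gamma)^4$, then gives the last factor in \eqref{block}.

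\emph{Step 5: summation.} Take $M=d+1$. By \eqref{block}, the block $\lambda_0$ and the blocks with $\lambda^d\le t^{1/2}$ add up to at most $Ct(1+t^{-3/2}|x-y_0|)^{-4}$.

For the other blocks let $\mathcal Rf=-\mathcal D_0\int_y^\infty f$, at time zero. Since $\mathcal D_\zeta\varphi_-^2=0$ and $\mathcal D_0$ is skew-symmetric,
$$\int\varphi_-^2\,w(0)\,dy=(4\zeta)^{-l}\int\varphi_-^2\,\mathcal R^lw(0)\,dy .$$
The function $\mathcal R^lw(0)$ vanishes for $y>y_0+1$. It is bounded, because for $y<y_0-1$ it is a linear combination of $X_0(u),\dots,X_{l-1}(u)$ with bounded coefficients. Apply \eqref{block} to $(\lambda/E)^l\chi_\lambda$. The block is at most $C\lambda^{-l}(\lambda^dt)^5\jb{x-y_0}^{-3}$. As $t\le\lambda^{2d}$, this is summable for $l=15d+1$.\qed

\begin{corollary}\label{stab}
Let $u_t=X(u)+\beta_3X_3(u)+f+h$ on $[0,t]$, with $\n u_{2k}\le B$, and let $\n{u^0}_{2k}\le B$. Then
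$$\n{u(t)-S_tu^0}_{L^\infty}\le C\Big[|\beta_3|t+\jb t\int_0^t\n f_{W^{k,1}}+\jb t^{7/4}\Big(\n{u(0)-u^0}_k+\int_0^t\n h_k\Big)\Big].$$
\end{corollary}

\proof By density we may work with Schwartz functions. The integrals $K_n$ give the uniform bounds required in Proposition \ref{lin}. With a partition of unity, that proposition bounds $dS_t$ by $C\jb t$ from $W^{k,1}$ to $L^\infty$. By Cauchy--Schwarz it bounds $dS_t$ by $C\jb t^{7/4}$ from $H^k$ to $L^\infty$. Moreover $dS_t(u)X_3(u)=X_3(S_tu)$. Now integrate the derivative of $S_{t-t'}u(t')$ in $t'$, and the derivative of $S_t$ along the segment from $u^0$ to $u(0)$.\qed

\subsection{Recurrent solutions are solitons}

\begin{proposition}\label{avg}
Uniformly over the solutions of $u_t=X_1(u)$ with $\n{u(0)}_6\le B$,
$$\lim_{\ell\to\infty}\frac1\ell\int_0^\ell\n{\Delta(u(t))}_0^2\,dt=0 .$$
\end{proposition}

We first define a reflection coefficient for $u\in H^6$. In this subsection $\zeta=k^2$, with $k=k_1+ik_2$ in the first quadrant. Put $m_\pm=\varphi_\pm'/\varphi_\pm$ and $n=m_+-ik=n_1+in_2$. Then
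$$n'=u-2ikn-n^2,\qquad n(x)=-\int_x^\infty u(y)e^{ik(y-x)}\frac{\varphi_+(y)}{\varphi_+(x)}\,dy .$$
The last quotient is bounded, so $n$ is in $L^2$ and tends to zero at infinity. Integrating the Riccati equation gives, as $x\to+\infty$,
\begin{equation}\label{jost}
\begin{split}
\frac{\varphi_+(x)}{\varphi_+(0)}&=\exp\Big(ikx+\frac1{2ik}\int_0^xu+\mathsf h(u,k)+o(1)\Big),\\
\mathsf h&:=\frac1{2ik}\Big(n(0)-\int_0^\infty n^2\Big).
\end{split}
\end{equation}
Multiply the imaginary part of the Riccati equation by $n_2/(k_1+n_2)$, where $k_1+n_2=\Im m_+>0$. This gives
$$\Im\int_0^\infty n^2=2k_2\int_0^\infty\frac{n_2^2}{k_1+n_2}+n_2(0)-k_1\log\Big(1+\frac{n_2(0)}{k_1}\Big)\ge0 .$$
So $\int_0^\infty n^2$ is a Herglotz function of $\zeta$. Hence $\mathsf h$ has finite boundary values for almost every $k>0$, and the same identity shows that $\Im m_+(0)>0$ there. This is a form of the theorem of \cite{DK}. We define, at $x=0$,
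$$\mathsf R(u)(k)=e^{2i\Im\mathsf h}\,\frac{\overline{m_+}-m_-}{m_+-m_-},\qquad|\mathsf R|\le1 .$$
The map $\mathsf R$ is Borel from $H^6$ to $L^2_{\rm loc}(0,\infty)$, being a pointwise limit.

\begin{lemma}\label{rigid}
Let $u(t)$ solve $u_t=X_1(u)$, and put $u=u(0)$. Suppose that $u^j=u(\cdot+x_j,t_j)$ fulfills $u^j\to u$ in $H^6$ and $\mathsf R(u^j)\to\mathsf R(u)$ in $L^2_{\rm loc}$, with $t_j\to\infty$. Then $\Delta(u)=0$.
\end{lemma}

\proof Let $\varphi_\pm$ evolve by \eqref{Lax}. At $+\infty$ one has $\p_t\log\varphi_+\to4ik^3$. Join $(0,0)$ to $(x_j,t_j)$ by a path which passes far to the right. By \eqref{jost},
\begin{equation}\label{phase}
\frac{\varphi_+(x_j,t_j)}{\varphi_+(0,0)}=e^{i\theta_j+\mathsf h(u)-\mathsf h(u^j)},\qquad\theta_j=kx_j+4k^3t_j+\frac{c_j}k ,
\end{equation}
where $c_j=\frac12\lim_{x\to\infty}\int_0^x(u^j-u)$. The limit exists because $u_t=\p(3u^2-u_2)$. Test this conservation law with a function passing from $0$ to $1$ on $[0,t_j^{2/3}]$. This gives $|c_j|\le C(|x_j|^{1/2}+t_j^{1/3})$.

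For real $k$ the transfer matrix from $(0,0)$ to $(x_j,t_j)$ is real and unimodular. It preserves $\det(\overline{\Psi_+},\Psi_-)$ and $\det(\Psi_+,\Psi_-)$. With \eqref{phase}, this means $\mathsf R(u^j)=e^{2i\theta_j}\mathsf R(u)$. Now $k^3\theta_j''=24t_jk^4+2c_j$. On a compact subinterval of $(0,\infty)$ we thus have $|\theta_j''|\ge t_j^{1/2}$ outside an interval of length $O(t_j^{-1/2})$. By van der Corput's lemma $e^{2i\theta_j}$ tends weakly to zero. Hence $\mathsf R(u)=0$, that is, $m_-=\overline{m_+}$ for almost every $k>0$. This relation propagates to all $x$.

Let $-\kappa^2<0$ be an eigenvalue of $L$. The evolution \eqref{Lax} preserves the norm of the eigenfunction, and the normalized eigenfunctions of $u^j$ converge, up to sign, to that of $u$. Move the origin so far to the right that $u$ and all $u^j$ are small on the positive half line. Then \eqref{phase} holds at $k=i\kappa$, the terms $\mathsf h$ are bounded, and the left hand side is bounded above and below in modulus. Thus $-\kappa x_j+4\kappa^3t_j+c_j/\kappa=O(1)$, which forces $x_j/t_j\to4\kappa^2$. So there is at most one negative eigenvalue. If there is none we put $\kappa=0$.

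The Herglotz function $g=G(x,x)=1/(m_--m_+)$ has argument $\pi/2$ almost everywhere on $(0,\infty)$. On $(-\infty,0)$ it is real and increasing, with at most one pole. Its exponential representation and its behavior at infinity give
$$g=\frac{\zeta-\omega(x)}{2\sqrt{-\zeta}\,(\zeta+\kappa^2)}$$
for some $\omega(x)\in[-\kappa^2,0]$. The equation $\mathcal D_\zeta g=0$ yields $\omega=\omega_0-u/2$ and $u_3=6uu_1-4\omega_0u_1$. Integrating twice we obtain $\Delta(u)=0$.\qed

\medskip\noindent{\it Proof of Proposition \ref{avg}.}
Suppose that the averages are at least $\delta>0$ for solutions $u^{(i)}$ and lengths $\ell_i\to\infty$. Let $\mathcal K$ be the set of data whose orbit stays in a fixed large closed ball of $H^6$, with the weak topology. By local compactness and uniqueness of solutions, $\mathcal K$ is compact and metrizable, and the flow acts on it continuously. On $\mathcal K\setminus\{0\}$ define measures by
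$$\mathfrak m_i(f)=\frac1{\ell_i}\int_0^{\ell_i}\!\int_\R f\big(u^{(i)}(\cdot+x,t)\big)\,dx\,dt .$$
They are uniformly locally finite, because $\int u^2e^{-|x|}dx$ is continuous, positive, and has bounded integrals. Let $\mathfrak m$ be a vague limit. It is invariant under translations and under the flow, and $\int u(0)^2d\mathfrak m<\infty$. As $u$ tends weakly to zero, $\Delta(u)(0)^2=o(\sum_{j\le2}u_j(0)^2)$, and the last sum has bounded integrals. Hence $\int\Delta(u)(0)^2d\mathfrak m\ge\delta$.

Let $\mathcal K_0$ be the set of $u\neq0$ for which the smallest median of $u^2dx$ is $0$. Translations identify $\mathcal K\setminus\{0\}$ with $\mathcal K_0\times\R$, and $\mathfrak m=\mathfrak n\otimes dx$. The time one map, followed by recentering, preserves $\mathfrak n$ and the $L^2$ norm. It therefore preserves the finite measure $\n u_0^2\,\mathfrak n$.

Apply Poincar\'e's recurrence theorem to the Borel map $u\mapsto(u,\mathsf R(u))$, which takes values in the separable metric space $H^6\times L^2_{\rm loc}$. We find that $\mathfrak n$-almost every $u$ fulfills the assumptions of Lemma \ref{rigid}. This contradicts $\int\n{\Delta(u)}_0^2\,d\mathfrak n\ge\delta$.\qed

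\section{Kodama's obstacle and end of the proof}\label{s7}

For a differential polynomial $\Phi$ put $\mathcal L\Phi=d\Phi\,X_1-dX_1\,\Phi$. The same formula, applied to $X_1\p^{-1}u$, gives the local expression $X_*=3\p(u\,\p X_1)-3u^2X_1$. The following lemma is a variant of the second order normal form of \cite{HK}.

\begin{lemma}\label{obst}
Every differential polynomial of weight $9$ can be written as
$$F=c_3X_3+c_*X_*+\mathcal L\Phi+\gamma_1u_1\Delta+\gamma_2u\,\p\Delta ,$$
with $\Phi$ in the span of $u_4$, $uu_2$, $u_1^2$, $u^3$.
\end{lemma}

\proof The polynomials of weight $9$ form a space of dimension $8$, so it suffices to prove linear independence. Assume that the right hand side vanishes. The coefficient of $u_7$ gives $c_3=0$. Then the coefficient of $uu_5$, which does not occur in $\mathcal L\Phi$, gives $c_*=0$.

Evaluate on a soliton $Q$, with $Q_2=cQ+3Q^2$. We get $(\p^2-6Q-c)\Phi(Q)=0$. The kernel of this operator is spanned by the odd function $Q_1$, while $\Phi(Q)$ is even. So $\Phi(Q)=0$. Writing $\Phi(Q)$ as a polynomial in $Q$, we see that $\Phi$ is a multiple of $\Delta$. The quadratic part of $\mathcal L\Delta$ is $3u_1u_4-3u_2u_3\ne0$, so $\Phi=0$. Finally $\gamma_1=\gamma_2=0$.\qed

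\medskip\noindent{\it Proof of Theorem \ref{main}.}
We estimate $r-r_a$; the bound for $s-s_a$ follows by symmetry. By \eqref{data}, $\n{u(0)+\frac32\varrho(0)}_k\le C\e^2$. Since $r=-\frac23u+O(\e)$ and $\varrho$ is uniformly Lipschitz,
\begin{equation}\label{red}
\n{r-r_a}_{L^\infty}\le\n{\tfrac23u+\varrho}_{L^\infty}+C\e+C\sup_y|x(y,t)-x^0(y-t)| .
\end{equation}
By Lemma \ref{shift}, the last term is $O(\e\jb t^{1/2})$ in general, and $O(\e^{2/3})$ for weighted data. We use Corollary \ref{stab} in the time $\tau$, with $\beta_1=\frac16$ and $\beta_2=-\frac{19}{360}\e$.

(i) In \eqref{ueq}, $F$ is a multiple of $X_3$ plus nonlinear terms, and all nonlinear polynomials are bounded in $W^{k,1}$. Therefore
$$\n{\tfrac23u+\varrho}_{L^\infty}\le C\big(\e^3t+\jb\tau\e^2t+\jb\tau^{7/4}(\e^2+\e^4t)\big)\le C\big(\e\jb t^{1/2}+\e^3t^2\big).$$

(ii) Decompose $F$ by Lemma \ref{obst}, put $\mathsf u=-\frac32\mathsf r$, and define
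$$\hat u=u-6\e^2\big(\Phi(u)+c_*X_1(u)\,\mathsf u\big).$$
By Lemma \ref{shift}, $|\mathsf u|\le C\e^{-1/3}$. Thus $\hat u-u$ is $O(\e^{5/3})$ in $H^{2k}$, and it is $O(\e^2)$ at $t=0$. In the coordinates $(x,t)$, \eqref{flux} gives
$$\mathsf u_x=u+O(\e),\qquad\mathsf u_t=\tfrac\e6(3u^2-u_2)-\tfrac32\e\big(\tfrac14\tilde s^2+\tfrac16\tilde s_2\big)+O(\e^2),$$
with remainders in $H^{N-d}$.

In the equation for $\hat u$, the terms $\e^3(\mathcal L\Phi+c_*X_*)$ cancel. The terms of order $\e^4$ which contain $\mathsf u$ undifferentiated are of two kinds. One is a multiple of $\mathsf u\,(dX_1\,X_2-dX_2\,X_1)=0$, and the other is $\mathsf u$ times a mixed polynomial. The terms of higher order are $O(\e^5\e^{-2/3})$ in $H^k$. We obtain
$$\hat u_t=\tfrac\e6X_1(\hat u)-\tfrac{19}{360}\e^2X_2(\hat u)+\e^3c_3X_3(\hat u)+\e^2f'+\e^3f''+\e^4\hat h .$$
Here $\n{\hat h}_k\le C$, and $f'$ is a sum of mixed polynomials multiplied by constants or by $\e^2\mathsf u$. Moreover
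$$f''=\gamma_1u_1\Delta(u)+\gamma_2u\,\p\Delta(u)+\gamma_0\tilde s_x\Delta(-\tfrac32\tilde s).$$
By Lemma \ref{sep}, $\int_0^t\n{f'}_{W^{k,1}}\le C\e^{-7/8}$. By interpolation,
$$\n{f''}_{W^{k,1}}\le C\big(\n{\Delta(u)}_0+\n{\Delta(u')}_0+\e\big)^{1/2},$$
where $u'$ is the mirror counterpart of $u$.

In the time $\tau$, both $u$ and $u'$ solve KdV up to $O(\e)$ in $H^6$. On each interval of fixed length $\ell$ they are therefore within $C\e e^{C\ell}$, in $H^2$, of exact solutions. Apply Proposition \ref{avg} on consecutive intervals, and let first $\e\to0$ and then $\ell\to\infty$. This shows that the time average of $\n{f''}_{W^{k,1}}$ over $[0,t]$ tends to zero, uniformly in the data and in $t\in[\e^{-3/2},T\e^{-2}]$. Hence
$$\int_0^t\n{f''}_{W^{k,1}}\le\delta(\e)t+C\e^{-3/2},\qquad\delta(\e)\to0 .$$
Corollary \ref{stab} and the bound $\jb\tau\le C/\e$ now give
\begin{align*}
\n{\tfrac23\hat u+\varrho}_{L^\infty}&\le C\big(\e^3t+\jb\tau(\e^{9/8}+\delta(\e)\e^3t+\e^{3/2})+\jb\tau^{7/4}\e^2\big)\\
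&\le C\e^{1/8}+C\delta(\e)\e^4t^2 .
\end{align*}
Together with \eqref{red}, this proves (ii).\qed

\end{document}
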